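\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\CC}{\mathcal{C}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\SL}{\mathrm{SL}_r}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sub}{Sub}

\begin{document}
\title{A Square Root Bound for the Very Ampleness of Theta Line Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\LL$ be the theta line bundle on the moduli space of semistable bundles of rank $r$ and fixed determinant of degree $d$ on a curve. We prove that if $r$ and $d$ are coprime, then $\LL^{\otimes N}$ is very ample for $N\geq55\sqrt r$, and for almost all $d$ already for $N\geq10\log r\log\log r$. The bound of Esteves and Popa is $r^2+r$. The same results hold on the moduli spaces of flags whose Hilbert functions are the stretched Littlewood-Richardson numbers.
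\end{abstract}
\maketitle

\setcounter{section}{-1}

\section{Introduction}\label{Intro}
Let $\nu^1,\dots,\nu^s$ be Young diagrams with at most $r$ rows and with $d$ boxes in all, where $r\geq2$. Put $h=\gcd(r,d)$ and $q=r/h$. The tensor product of the corresponding representations of $\SL$ can acquire invariants only when the diagrams are stretched by a multiple of $q$, so the stretched Littlewood-Richardson numbers attached to them are
\[P(N)=\dim(V_{Nq\nu^1}\otimes\dots\otimes V_{Nq\nu^s})^{\SL}.\]
This is the Hilbert function of an ample line bundle $\LL$ on a moduli space $\MM$ of $s$-tuples of flags. It is known that $P(1)=1$ forces $P(N)=1$ \cite{KTW} and that $P(1)=2$ forces $P(N)=N+1$. The second statement was conjectured in \cite{KTT} and proved by Ikenmeyer \cite{Ik} and Sherman \cite{Sh1}. Sherman's proof works by ruling out base points of $\LL$ when $P(1)=2$.

With no hypothesis on $P(1)$, how far must one stretch before $\LL^{\otimes N}$ is free of base points, or embeds $\MM$? The question is best known for the moduli space $\MM=SU_X(r,\Lambda)$ of semistable bundles of rank $r$ and determinant $\Lambda$ of degree $d$ on a smooth projective curve $X$ of genus $g\geq2$. There $\LL$ is the ample generator of the Picard group. Popa and Roth \cite{PR} obtained base point freeness at a level of about $r^2/4$, and Esteves and Popa \cite{EP} obtained an embedding of the stable locus for $N\geq r^2+r$. Popa proposed that bounds linear in $r$ should hold; see \cite{Po1,Po2}. The dimension counts behind these results were extended to parabolic bundles in \cite{Ga} and to quivers in \cite{BDF}. For linear matrices, the analogue of base point freeness is known at a linear level, by work of Derksen and Makam \cite{DM} and Iwamasa \cite{Iw}.

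We show that far less than a linear level is needed when $h$ is small. Expand $d/r=[a_0;a_1,\dots,a_k]$ as a continued fraction and let
\[\Sigma=a_1+\dots+a_k,\]
with $\Sigma=0$ if $r$ divides $d$. The next two statements hold for the moduli spaces of flags, with any $s$, and for the spaces $SU_X(r,\Lambda)$, with any $X$.

\begin{thm}\label{Main}
Suppose that
\[N>h^2+h\cdot\min\{\,8\Sigma+2,\ 54\sqrt r\,\}.\]
Then $\LL^{\otimes N}$ is base point free, and the morphism it defines embeds the stable locus of $\MM$.
\end{thm}

When $h=1$ every point of $\MM$ is stable. Moreover, as $r\to\infty$, one has $\Sigma=(12/\pi^2+o(1))\log r\log\log r$ for all but a proportion $o(1)$ of the residues $d$ prime to $r$ \cite{ABH}. Since $96/\pi^2<10$, we obtain the following.

\begin{cor}\label{Coprime}
If $r$ and $d$ are coprime, then $\LL^{\otimes N}$ is very ample on $\MM$
\begin{enumerate}
\item for $N\geq55\sqrt r$;
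\item for $N\geq8\Sigma+4$;
\item for $N\geq10\log r\log\log r$, unless $d$ lies in a set of residues modulo $r$ whose proportion among those prime to $r$ tends to $0$ as $r\to\infty$.
\end{enumerate}
\end{cor}

\begin{rem}
Theorem \ref{Main} gains nothing over the quadratic bounds when $r$ divides $d$. No constant can serve in that case, since by an observation of Popa and strange duality there are base points at arbitrarily high level; see \cite[Section 2]{Be} and \cite{MO}. We do not know whether an absolute constant suffices when $h=1$.
\end{rem}

Our starting point is the one taken in \cite{Sh1}, following Belkale \cite{Bel} and Schofield \cite{Sch}, and in \cite{PR,EP}. A base point $V$ receives a nonzero map from every test object $W$, and the images of these maps form a large family of subobjects of $V$. The tangent space to such a family at $A$ lies in $\Hom(A,V/A)$. The usual estimates for this space contain the term $\rk A\cdot\rk(V/A)$, which is the origin of the quadratic bounds. We show that this term can be divided by the square of the denominator of any slope separating the two objects.

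\begin{thm}\label{HomIntro}
Let $\mu$ be a rational number with denominator $q$ and sum of partial quotients $\Sigma$. If $A$ and $C$ are vector bundles on $X$ with $\mu_{\max}(A)\leq\mu\leq\mu_{\min}(C)$, then
\[\dim\Hom(A,C)\leq\frac{\rk A\,\rk C}{q^2}+(4\Sigma+1)(\rk A\deg C-\rk C\deg A).\]
\end{thm}

The proof runs a Euclidean algorithm on the pair $(A,C)$ and controls it by a separately concave function of the two slopes. This device is borrowed from Burkholder's proofs of martingale inequalities \cite{Bu}. It gives the first bound in Theorem \ref{Main}. The second bound requires a further argument, in which a family of subobjects is cut down by incidence conditions at points, as in the estimates for Quot schemes in \cite{Po1,PR}.

\subsection{Notation}
The ground field is $\mathbb{C}$, and $\hom$ denotes the dimension of $\Hom$. We put $p=d/h$ and $\mu=p/q=d/r$. We speak of the \emph{flag case} and the \emph{curve case}.

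\section{Preliminaries}\label{Prelim}

\subsection{The Two Categories}\label{Categories}
In the curve case, $\CC$ is the category of coherent sheaves on $X$, with the usual rank and degree.

In the flag case, fix an integer $\ell$ larger than the number of columns of every $\nu^i$. Let $\CC$ be the category of finite dimensional representations of the quiver with a central vertex $o$ and $s$ arms
\[(i,\ell)\to(i,\ell-1)\to\dots\to(i,1)\to o,\qquad i=1,\dots,s.\]
Set $\rk A=\dim A_o$ and $\deg A=\sum_{i,j}\dim A_{i,j}$. An $s$-tuple of flags in $\mathbb{C}^r$ gives an object $V$ of rank $r$ and degree $d$. Here $V_{i,j}$ is the step of the $i$th flag whose dimension is the length of the $j$th column of $\nu^i$.

In both cases $\Ext^2$ vanishes on $\CC$. We write $\chi=\dim\Hom-\dim\Ext^1$. An object of rank $0$ is called \emph{torsion}, and its degree is its length. A subobject is \emph{saturated} if the quotient by it is torsion-free. The saturation of $A$ is written $\overline A$.

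The slope of a nonzero object is $\mu(A)=\deg A/\rk A$, which is $+\infty$ for torsion objects. We let $\mu_{\max}(A)$ be the largest slope of a nonzero subobject and $\mu_{\min}(A)$ the smallest slope of a nonzero quotient. For $A=0$ these are $-\infty$ and $+\infty$. Harder-Narasimhan filtrations exist. The semistable objects of a given finite slope form an abelian category of finite length. Its simple objects are the stable ones, and their endomorphisms are scalars. See \cite{LP,King} for these facts. In the flag case, semistability is the parabolic semistability of \cite{Sh1}. We set
\[A\wedge C=\rk A\deg C-\rk C\deg A,\qquad\delta(A)=p\rk A-q\deg A.\]
If $E$ is semistable of slope $\mu$ and $A\subseteq E$, then
\begin{equation}\label{Wedge}
\delta(A)\geq0,\qquad A\wedge(E/A)=\frac{\rk E}{q}\,\delta(A).
\end{equation}

\subsection{Places and Fibers}\label{Places}
In the curve case, a \emph{place} is a point $x$ of $X$, and $A_x$ denotes the fiber of $A$ at $x$. In the flag case, we take as places infinitely many formal copies of the vertex $o$, with $A_x=A_o$ for each. A torsion-free object has fibers of dimension equal to its rank, and the fibers of a saturated subobject are subspaces of these. We need two more facts.
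\begin{itemize}
\item[(P1)] If $A$ is torsion-free and $T$ is torsion, then $\hom(A,T)\leq\rk A\deg T=A\wedge T$.
\item[(P2)] If $A\to C$ is an injection of torsion-free objects with torsion cokernel $T$, then $A_x\to C_x$ is bijective at all but at most $\deg T$ places.
\end{itemize}
Both are clear for curves. In the flag case the arrows of a torsion-free object are injective, so $\dim A_{i,j}\leq\rk A$. This gives (P1) for simple $T$, hence for all $T$. In (P2) there are then no exceptional places.

\subsection{Parameter Spaces}\label{Parameter}
For torsion-free $E$, let $\Sub(E)$ be the scheme of saturated subobjects of $E$. It is open in a disjoint union of Quot schemes or quiver Grassmannians, and its Zariski tangent space at $A$ is $\Hom(A,E/A)$ \cite{LP,Sch}.

We next define a variety $B$ of \emph{test objects} of level $N\geq1$. In the curve case, $B$ is the open subset of a Quot scheme from which one constructs the moduli space of semistable bundles of rank $Nq$ and degree $N(p-q(g-1))$. In the flag case, consider the affine space of representations $W$ with
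\[\dim W_{i,j}=Nq(\ell+1-j),\qquad\dim W_o=N(qs\ell-p)>0.\]
Let $B$ be the open subset on which all the arrows $(i,j+1)\to(i,j)$ are injective. Its complement has codimension at least $2$.

We denote a point of $B$ by the object $W$ that it carries. In both cases $B$ is smooth and irreducible, the Kodaira-Spencer map $T_WB\to\Ext^1(W,W)$ is surjective, and
\begin{equation}\label{Test}
\chi(W,A)=-N\delta(A)\ \text{ for all }A,\qquad\Ext^1(W,T)=0\ \text{ for torsion }T.
\end{equation}
The first formula comes from Riemann-Roch or from the Euler form of the quiver. The second is clear for curves. In the flag case, if $T$ is the simple object at $(i,j)$, then $\Ext^1(W,T)$ is dual to the kernel of the arrow of $W$ entering $(i,j)$, and is zero if there is no such arrow.

\section{GIT}\label{GIT}

\subsection{Theta Sections of $\LL^{\otimes N}$}\label{Theta}
In the flag case, $\MM$ is the quotient by $\SL$ of a product of flag varieties, linearized by the weights $q\nu^i$. Equivalently, it is the moduli space of semistable objects of $\CC$ with the dimension vector of $V$. The linearization descends to an ample bundle $\LL$ with $h^0(\LL^{\otimes N})=P(N)$; see \cite{DW,King,Sh1,Sh2}. In both cases, a point of $\MM$ is a semistable object taken up to its stable factors. A nonzero tangent vector at a stable point $V$ is given by a nonsplit extension of $V$ by itself.

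Let $V$ be semistable of slope $\mu$ and let $W\in B$. Locally in families, $\Hom(W,V)$ and $\Ext^1(W,V)$ are the kernel and cokernel of a two-step complex of vector bundles. The two ranks are equal by (\ref{Test}). For fixed $W$, the determinant of the complex is a section $\theta_W$ of $\LL^{\otimes N}$, which vanishes at $V$ exactly when $\Hom(W,V)\neq0$. For curves this is due to Drezet and Narasimhan \cite{DN}. In the flag case the complex is
\[\bigoplus_{v}\Hom(W_v,V_v)\longrightarrow\bigoplus_{v\to w}\Hom(W_v,V_w),\]
and its determinant is an invariant section of $\bigotimes_{i,j}(\det V_{i,j})^{-Nq}$, as required.

Now fix $V$, of any positive rank, and let
\[\Theta_V=\{W\in B:\Hom(W,V)\neq0\}.\]

\begin{lem}\label{Divisor}
If $\Theta_V\neq B$, then $\Theta_V$ is nonempty and of pure codimension $1$.
\end{lem}
\begin{proof}
It is locally defined by one equation, so we need only find a point of it. In the curve case, let $W$ vary through its twists by line bundles of degree $0$. The determinant becomes a section of a line bundle on the Jacobian whose class is $\rk V\rk W$ times the principal polarization, so it has a zero. In the flag case, the determinant is a nonzero polynomial in $W$. It has nonzero weight under the scalars acting on $W_o$, so it is not constant. Its zero set meets $B$, because the complement of $B$ has codimension at least $2$.
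\end{proof}

\subsection{The Theorem Translated}\label{Translation}
Suppose $q\geq2$. Dirichlet's approximation theorem gives a reduced fraction $\mu'=p'/q'$ such that $e=pq'-p'q$ satisfies
\begin{equation}\label{Dirichlet}
1\leq q'\leq\sqrt q,\qquad 1\leq|e|\leq\sqrt q.
\end{equation}
We fix one. Passing to dual bundles, or to dual flags and complementary diagrams, leaves $(\MM,\LL)$ unchanged and replaces $\mu$ by an integer minus $\mu$. So in proving the second bound of Theorem \ref{Main} we may assume that $e>0$, that is, $\mu'<\mu$. If $q=1$, the first bound is the smaller one. It therefore suffices to work under one of the following hypotheses.
\begin{itemize}
\item[(H1)] $N>h^2+(8\Sigma+2)h$.
\item[(H2)] $q\geq2$, $\mu'<\mu$, and $N>h^2+54h\sqrt r$.
\end{itemize}

Let $E$ be torsion-free, and let $Z\subseteq B$ be closed and irreducible. Over a dense open subset of $Z$, the spaces $\Hom(W,E)$ form a vector bundle. We denote its rank by $\rho(Z,E)$, and we call a general point $(W,\phi)$ of its total space a \emph{general pair}. The saturation of the image of $\phi$ is written $I(\phi)$.

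\begin{thm}\label{Translated}
Assume \textnormal{(H1)} or \textnormal{(H2)}. Let $E$ be semistable of slope $\mu$ and rank at most $2r$. Let $Z\subseteq B$ be closed and irreducible of codimension $c\leq1$, with $\rho(Z,E)\geq1$. Then $I(\phi)$ has slope $\mu$ for a general pair $(W,\phi)$. If $I(\phi)=E$ for a general pair, then $\rho(Z,E)\leq c$.
\end{thm}

The deduction of Theorem \ref{Main} follows the pattern of \cite{EP}.

\begin{proof}[Proof that Theorem \ref{Translated} implies Theorem \ref{Main}]
Let $V$ be stable of slope $\mu$ and rank at most $r$. If $\Theta_V=B$, we apply Theorem \ref{Translated} with $E=V$ and $Z=B$. Stability gives $I(\phi)=V$, so $1\leq\rho(B,V)\leq0$, which is absurd. Hence $\Theta_V\neq B$. Given any point of $\MM$, a general $W$ thus has no nonzero map to any of its stable factors, and $\theta_W$ does not vanish there. This proves base point freeness.

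Now let $V$ be a stable point of $\MM$. By Lemma \ref{Divisor} we can choose a component $Z$ of $\Theta_V$, of codimension $1$. Theorem \ref{Translated} gives $\rho(Z,V)=1$.

Let $V'$ be a stable factor of another point of $\MM$, so that $V'\not\cong V$. Suppose $\rho(Z,V')\geq1$, and put $E=V\oplus V'$. For a general pair, both components of $\phi$ are nonzero. The only subobjects of $E$ of slope $\mu$ are $V$, $V'$ and $E$. So $I(\phi)=E$ and $\rho(Z,E)\leq1$, whereas $\rho(Z,E)\geq2$. Hence $\rho(Z,V')=0$ for every such factor. For general $W\in Z$, the section $\theta_W$ therefore vanishes at $V$ and not at the other point.

Finally, let $0\to V\to E\to V\to0$ represent a nonzero tangent vector at $V$. The only subobjects of $E$ of slope $\mu$ are $V$ and $E$. If $\rho(Z,E)\geq2$, then a general $\phi$ does not land in $V$. So $I(\phi)=E$ and $\rho(Z,E)\leq1$, a contradiction. Hence for general $W\in Z$, the generator of $\Hom(W,V)$ does not lift to $E$. In other words, the two-step complex has corank $1$ at $V$, and its derivative induces a nonzero map from kernel to cokernel. So $\theta_W$ vanishes at $V$ with nonzero derivative in the given direction.

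The morphism defined by $\LL^{\otimes N}$ is proper, separates each stable point from all other points, and is an immersion at stable points. It therefore embeds the stable locus.
\end{proof}

\section{Dominant Maps}\label{Dominant}
Call a map in $\CC$ \emph{dominant} if its cokernel is torsion. For a nonzero torsion-free object $I$, let $\bD(I)$ be the scheme of pairs $(W,\phi)$ with $W\in B$ and $\phi:W\to I$ dominant. The following count is a form of the one in \cite{Sch} and \cite[Section 3]{Sh1}.

\begin{prop}\label{Count}
We have $\dim\bD(I)\leq\dim B-N\delta(I)$. The image of $\bD(I)$ in $B$ has dimension at most $\dim B-N\delta(I)-1$.
\end{prop}
\begin{proof}
The Zariski tangent space at $(W,\phi)$ sits in an exact sequence
\[0\to\Hom(W,I)\to T_{(W,\phi)}\bD(I)\to T_WB\to\Ext^1(W,I).\]
The last map is the composite
\[T_WB\to\Ext^1(W,W)\to\Ext^1(W,\phi(W))\to\Ext^1(W,I).\]
Each of these three maps is surjective: the first by Section \ref{Parameter}, the second because $\Ext^2=0$, and the third by (\ref{Test}). So the tangent space has dimension $\dim B+\chi(W,I)=\dim B-N\delta(I)$. The nonempty fibers of $\bD(I)\to B$ have positive dimension, since $\phi$ can be scaled.
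\end{proof}

\section{Outline of the Proof of Theorem \ref{Translated}}\label{Outline}
Suppose that $I=I(\phi)$ has $\delta=\delta(I)\geq1$. By Proposition \ref{Count}, $I$ moves in a family of dimension at least $N\delta$. Under (H1), this contradicts the bound on $\Hom(I,E/I)$ proved in Section \ref{HomSection}.

That bound is weak when $\mu$ is very close to a fraction $\mu'$ of small denominator. The reason is that $I$ and $E/I$ may then share stable pieces $J$ of slope $\mu'$ with large multiplicity. Under (H2) we therefore pass to a subfamily, of codimension $O(\delta\sqrt r)$ when $h=1$. First we fix the part of $I$ with slopes above $\mu'$, for which Section \ref{HomSection} has a better bound. Then we impose the incidence conditions of Section \ref{PinSection}, which leave only finitely many possibilities for $J$. If the subfamily is still large, then $I$ has a quotient $J^{\oplus n}$ with $n$ large. But $J$ is now fixed, so a second use of Proposition \ref{Count} shows that too few test objects dominate $J^{\oplus n}$.

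\section{Proof of Theorem \ref{Translated}}\label{MainProof}
Put $\rho=\rho(Z,E)$. Let $\bH$ be a dense open subset of the total space of the bundle of pairs $(W,\phi)$, small enough that $\phi\neq0$ and that $\phi\mapsto I(\phi)$ is a morphism $\bH\to\Sub(E)$. Then
\begin{equation}\label{DimH}
\dim\bH=\dim B-c+\rho\geq\dim B.
\end{equation}
The fiber of $\bH$ over $I\in\Sub(E)$ is contained in $\bD(I)$. If $I(\phi)=E$ on $\bH$, then Proposition \ref{Count} gives $\dim\bH\leq\dim B$, so $\rho\leq c$. This is the second assertion.

For the first, suppose that $\delta=\delta(I(\phi))$, which is constant on $\bH$, is at least $1$. By (\ref{Wedge}) and $\rk E\leq2r$, every $A\subseteq E$ satisfies
\begin{equation}\label{Sizes}
\frac{\rk A\,\rk(E/A)}{q^2}\leq h^2,\qquad A\wedge(E/A)\leq2h\,\delta(A).
\end{equation}

Assume (H1). By (\ref{DimH}) and Proposition \ref{Count}, the image of $\bH$ in $\Sub(E)$ has dimension at least $N\delta$. At a point $I$ of this image, Proposition \ref{HomBound}(a) and (\ref{Sizes}) give
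\[N\delta\leq\hom(I,E/I)\leq h^2+(8\Sigma+2)h\delta.\]
Since $\delta\geq1$, this contradicts (H1).

Assume (H2). Let $I_+(\phi)$ be the step of the Harder-Narasimhan filtration of $I(\phi)$ formed by the factors of slope greater than $\mu'$. It is saturated in $E$, and it may be zero. After shrinking $\bH$, we may assume that it defines a second morphism $\bH\to\Sub(E)$. Choose a point of $\bH$, and let $I_+\subseteq I$ be the two subobjects there. Since $\mu_{\max}(I/I_+)\leq\mu'<\mu$, we have $\delta(I_+)\leq\delta$. By Proposition \ref{HomBound}(b) and (\ref{Sizes}), every component of the fiber $\{I_+(\phi)=I_+\}$ has codimension in $\bH$ at most
\begin{equation}\label{FirstCut}
\hom(I_+,E/I_+)\leq h^2+2h(9q'+8e+1)\delta.
\end{equation}

Next apply Proposition \ref{Pin} to $F=E/I_+$ and $A_0=I/I_+$. It gives a subscheme $S$ of $\Sub(F)$ through $A_0$, and a finite set $\JJ$ of stable objects of slope $\mu'$. As $I_+\wedge(E/I)\geq0$, the number of local equations of $S$ is
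\begin{equation}\label{SecondCut}
2q'\,(I/I_+)\wedge(E/I)\leq2q'\,I\wedge(E/I)\leq4hq'\delta.
\end{equation}
Consider the locus in $\bH$ where $I_+(\phi)=I_+$ and $I(\phi)/I_+\in S$. It contains the chosen point. Let $\bH'$ be one of its irreducible components. Adding (\ref{FirstCut}) and (\ref{SecondCut}), we find that
\begin{equation}\label{Codim}
\dim\bH'\geq\dim\bH-u\delta,\qquad\text{where }u=h^2+22h(q'+e).
\end{equation}
Let $t$ be the dimension of the image of $\bH'$ in $S$. Proposition \ref{Count} gives $\dim\bH'\leq t+\dim B-N\delta$. With (\ref{DimH}) and (\ref{Codim}), this yields
\begin{equation}\label{Lower}
N\delta\leq u\delta+t.
\end{equation}

We now bound $t$ from above. Suppose $t>0$, and let $n=\lceil q't/(2r)\rceil$. The tangent space to $S$ has dimension at least $t$ at each point of the image of $\bH'$. So by Proposition \ref{Pin}, for each $(W,\phi)\in\bH'$ the object $I(\phi)/I_+$ surjects onto $J^{\oplus n}$ for some $J\in\JJ$. Then $W$ has a dominant map to $J^{\oplus n}$. We have $\delta(J)=e\rk J/q'\geq e$, and $\JJ$ is finite. By Proposition \ref{Count}, the image of $\bH'$ in $B$ has dimension at most $\dim B-Nne-1$.

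On the other hand, the fibers of $\bH\to B$ have dimension $\rho$. So by (\ref{Codim}) the same image has dimension at least $\dim Z-u\delta\geq\dim B-1-u\delta$. Therefore $Nne\leq u\delta$, and
\begin{equation}\label{Upper}
t\leq\frac{2ru\delta}{Neq'}.
\end{equation}
This also holds if $t=0$.

Together, (\ref{Lower}) and (\ref{Upper}) give $N(N-u)\leq2ru/(eq')$. Since $q'+e\leq2eq'$, we have $u/(eq')\leq h^2+44h\leq45h^2$. Hence $N\leq u+h\sqrt{90r}$. By (\ref{Dirichlet}), $u\leq h^2+44h\sqrt r$. So $N<h^2+54h\sqrt r$, contrary to (H2). \qed

\section{A Bound on Hom}\label{HomSection}
Part (a) of the next proposition contains Theorem \ref{HomIntro}.

\begin{prop}\label{HomBound}
Let $A$ and $C$ be torsion-free, with $\mu_{\max}(A)\leq\mu\leq\mu_{\min}(C)$. Then
\[\hom(A,C)\leq\frac{\rk A\,\rk C}{q^2}+\kappa\cdot A\wedge C\]
\begin{enumerate}
\item[(a)] with $\kappa=4\Sigma+1$;
\item[(b)] with $\kappa=9q'+8e+1$, provided that $\mu'<\mu$ and $\mu_{\min}(A)>\mu'$.
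\end{enumerate}
\end{prop}

We prove the two parts together. Let $(\alpha,\lambda)=(-\infty,1)$ in case (a), and $(\alpha,\lambda)=(\mu',q'+1)$ in case (b). Call a pair $(A,C)$ of nonzero objects \emph{admissible} if $A$ is torsion-free, $\mu_{\min}(A)>\alpha$, and $\mu_{\max}(A)\leq\mu_{\min}(C)$. Here $C$ may have torsion. For such a pair, $A\wedge C$ is a nonnegative integer.

\begin{lem}\label{Concave}
Let $\psi$ be a nonnegative function on $\{(x,y)\in\mathbb{R}^2:x\leq y\}$ which is concave in each variable separately. Suppose that $\psi(z,z)\geq m^{-2}$ for every rational $z>\alpha$ of denominator $m$. Then every admissible pair satisfies
\[\hom(A,C)\leq\Psi(A,C):=\lambda\cdot A\wedge C+\rk A\,\rk C\cdot\psi(\mu(A),\mu(C)),\]
where the last term is read as $0$ if $C$ is torsion.
\end{lem}
\begin{proof}
We use lexicographic induction on $(\rk A+\rk C,\ A\wedge C)$. If $C$ is torsion, the claim follows from (P1). So assume $\rk C>0$.

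Suppose $C$ has a subobject $C'$ such that $(A,C')$ and $(A,C/C')$ are both admissible. Both pairs precede $(A,C)$ in the induction, and
\[\Psi(A,C')+\Psi(A,C/C')\leq\Psi(A,C).\]
If neither piece is torsion, this is concavity in $y$. If one piece is torsion, it holds because a nonnegative concave function on $[x,\infty)$ is nondecreasing. Since $\hom$ is subadditive, the claim follows. We say that we \emph{split $C$ along $C'$}. In the same way, concavity in $x$ lets us split $A$ along $A'$ whenever $(A',C)$ and $(A/A',C)$ are both admissible.

If $C$ has torsion, we split it along its torsion subobject. If $A$ or $C$ is torsion-free and not stable, we split it along a stable subobject of maximal slope. So we may assume that both are stable. If they have the same slope $z$, then both ranks are multiples of the denominator of $z$, and $\hom(A,C)\leq1\leq\Psi(A,C)$. So assume $\mu(A)<\mu(C)$ and $\Hom(A,C)\neq0$.

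If some nonzero map $A\to C$ is not surjective, its image $C'$ has $\mu_{\min}(C')\geq\mu(A)$, and we split $C$ along $C'$. So assume that all nonzero maps are surjective. Let $K\neq0$ be the kernel of one of them.

Suppose $\mu_{\max}(K)>\alpha$. Let $A'\subseteq K$ be stable of maximal slope. Then $\alpha<\mu(A')\leq\mu(A)$. The object $A/A'$ is an extension of $C$ by $K/A'$, so it is torsion-free and $\mu_{\max}(A/A')\leq\mu(C)$. It is a quotient of $A$, so $\mu_{\min}(A/A')>\alpha$. We can therefore split $A$ along $A'$.

There remains the possibility that $\mu_{\max}(K)\leq\alpha$, which occurs only in case (b). At any place $x$, every nonzero element of $\Hom(A,C)$ gives a surjection $A_x\to C_x$. The linear maps which are not surjective form a cone of codimension $\rk K+1$. Hence $\hom(A,C)\leq\rk K+1$. Since $\mu(C)>\mu'\geq\mu(K)$, we also have
\[A\wedge C=K\wedge C\geq\rk K\,\rk C\,(\mu(C)-\mu')\geq\rk K/q'.\]
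Thus $\hom(A,C)\leq q'\,A\wedge C+1\leq\lambda\cdot A\wedge C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{HomBound}]
We may assume that $A$ and $C$ are nonzero. For $w\in\mathbb{R}$ define, on $\{x\leq y\}$,
\[\psi^-_w(x,y)=\begin{cases}1&x\leq w,\\[2pt] \dfrac{y-x}{y-w}&x>w,\end{cases}\qquad\qquad
\psi^+_w(x,y)=\begin{cases}1&y\geq w,\\[2pt] \dfrac{y-x}{w-x}&y<w.\end{cases}\]
For fixed $y$, the function $\psi^-_w$ is constant or is the minimum of $1$ and an affine function. For fixed $x$, it is constant or equals $1-(x-w)/(y-w)$ with $x>w$. So it is separately concave, and by symmetry so is $\psi^+_w$. If $x\leq\mu\leq y$ and $\epsilon>0$, then
\begin{equation}\label{Weak}
\psi^-_{\mu-\epsilon}(x,y)\leq\frac{y-x}{\epsilon},\qquad\psi^+_{\mu+\epsilon}(x,y)\leq\frac{y-x}{\epsilon}.
\end{equation}

Lemma \ref{Gaps} provides positive numbers $\gamma_n$, for $1\leq n<q$, with the following property. Every rational $z>\alpha$ of denominator at most $n$ is at distance at least $\epsilon_n=1/(n\gamma_n)$ from $\mu$. Put
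\[\psi=\frac1{q^2}+\sum_{n=1}^{q-1}\Big(\frac1{n^2}-\frac1{(n+1)^2}\Big)\big(\psi^-_{\mu-\epsilon_n}+\psi^+_{\mu+\epsilon_n}\big).\]
Let $z>\alpha$ have denominator $m$. For $m\leq n<q$, one of the two functions in the $n$th term equals $1$ at $(z,z)$. So $\psi(z,z)\geq m^{-2}$, and Lemma \ref{Concave} applies. By (\ref{Weak}) and the inequality $n(n^{-2}-(n+1)^{-2})\leq2/(n(n+1))$,
\[\psi(\mu(A),\mu(C))\leq\frac1{q^2}+4\Gamma\,(\mu(C)-\mu(A)),\qquad\text{where }\Gamma=\sum_{n=1}^{q-1}\frac{\gamma_n}{n(n+1)}.\]
This proves the inequality with $\kappa=\lambda+4\Gamma$. By Lemma \ref{Gaps}, we can take $\Gamma\leq\Sigma$ in case (a) and $\Gamma\leq2q'+2e$ in case (b).
\end{proof}

\begin{rem}
The factor $4\Sigma+1$ in (a) cannot be replaced by a constant. For $2\leq m\leq g+1$ there is a stable bundle $C$ of rank $m$ and degree $1$ with $h^0(C)\geq m-1$ \cite{BGN}. Take $A=\OO_X$ and $\mu=1/m$, so that $A\wedge C=1$ and $\Sigma=m$.
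\end{rem}

\section{Incidence Conditions on a Subobject}\label{PinSection}
It remains to construct the subscheme $S$ used in Section \ref{MainProof}. In effect, we give $F$ a parabolic structure for which it becomes semistable of slope $\mu'$, with $A_0$ as a subobject of the same slope.

\begin{prop}\label{Pin}
Let $F$ be torsion-free, and let $A_0\subseteq F$ be saturated, with $\mu_{\max}(A_0)\leq\mu'\leq\mu_{\min}(F/A_0)$. Let $Y\subseteq\Sub(F)$ consist of the subobjects with the rank and degree of $A_0$. There exist a closed subscheme $S\subseteq Y$ containing $A_0$ and a finite set $\JJ$ of stable objects of slope $\mu'$ such that:
\begin{enumerate}
\item $S$ is locally defined in $Y$ by $2q'\,A_0\wedge(F/A_0)$ equations.
\item If $A\in S$ and $T_AS\neq0$, there is a surjection $A\to J^{\oplus n}$ with $J\in\JJ$ and $n\geq q'\dim T_AS/\rk F$.
\end{enumerate}
\end{prop}

Put $\tau(A)=2(q'\deg A-p'\rk A)$. A \emph{marking} of $F$ consists of finitely many lines $L_i\subseteq F_{x_i}$ and hyperplanes $H_j\subseteq F_{y_j}$, where the places $x_i$, $y_j$ are all distinct. Given a marking, define for saturated $A\subseteq F$
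\[\hat\tau(A)=\tau(A)+\#\{i:L_i\subseteq A_{x_i}\}-\#\{j:A_{y_j}\not\subseteq H_j\}.\]

\begin{lem}\label{Supermodular}
Let $A,A'\subseteq F$ be saturated, and let $T=\overline{A+A'}/(A+A')$. For every marking,
\[\hat\tau(A\cap A')+\hat\tau(\overline{A+A'})\geq\hat\tau(A)+\hat\tau(A')+\deg T.\]
\end{lem}
\begin{proof}
Consider $\hat\tau(A\cap A')+\hat\tau(\overline{A+A'})-\hat\tau(A)-\hat\tau(A')$. The terms $\tau$ contribute $2q'\deg T$. By (P2), at all but at most $\deg T$ places, the fiber of $\overline{A+A'}$ is $A_x+A'_x$. At those places the fiber of $A\cap A'$ is $A_x\cap A'_x$, by a count of dimensions, and a marked line or hyperplane contributes at least $0$. At any other place it contributes at least $-1$.
\end{proof}

\begin{lem}\label{Marking}
There is a marking with $-\tau(A_0)$ lines, all lying in fibers of $A_0$, and $\tau(F/A_0)$ hyperplanes, all containing fibers of $A_0$, such that $\hat\tau(A_0)=\hat\tau(F)=0$ and $\hat\tau(A)\leq0$ for every saturated $A\subseteq F$.
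\end{lem}
\begin{proof}
We add the lines one at a time, keeping $\hat\tau\leq0$ on the saturated subobjects of $A_0$. This holds for the empty marking, since $\mu_{\max}(A_0)\leq\mu'$. Suppose that $\hat\tau(A_0)<0$ at some stage. By Lemma \ref{Supermodular} there is a largest saturated $A\subseteq A_0$ with $\hat\tau(A)=0$, and it has smaller rank than $A_0$. At a new place $x$, mark a line of $(A_0)_x$ which is not in $A_x$. The condition is preserved, and $\hat\tau(A_0)$ goes up by $1$. After $-\tau(A_0)$ steps we have $\hat\tau(A_0)=0$ and $\hat\tau(F)=\tau(F/A_0)$.

We then add the hyperplanes, keeping $\hat\tau(A)\leq\hat\tau(F)$ for saturated $A\supseteq A_0$. This holds at the start, since $\mu_{\min}(F/A_0)\geq\mu'$. Suppose that $\hat\tau(F)>0$ at some stage. By Lemma \ref{Supermodular} there is a smallest saturated $A\supseteq A_0$ with $\hat\tau(A)=\hat\tau(F)$, and it has larger rank than $A_0$. At a new place $y$, mark a hyperplane which contains $(A_0)_y$ and does not contain $A_y$. The condition is preserved, $\hat\tau(F)$ goes down by $1$, and nothing changes on subobjects of $A_0$. After $\tau(F/A_0)$ steps we have $\hat\tau(F)=0$.

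Finally, for any saturated $A$, Lemma \ref{Supermodular} gives
\[\hat\tau(A)\leq\hat\tau(A\cap A_0)+\hat\tau(\overline{A+A_0})\leq0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pin}]
Fix the marking of Lemma \ref{Marking}. Define $S\subseteq Y$ by the vanishing of the maps $L_i\to(F/A)_{x_i}$ and $A_{y_j}\to F_{y_j}/H_j$. Then $A_0\in S$, and the number of equations is
\[-\tau(A_0)\rk(F/A_0)+\tau(F/A_0)\rk A_0=2q'\,A_0\wedge(F/A_0).\]
This proves (1).

Call a saturated subobject \emph{tight} if $\hat\tau$ vanishes on it. Every point of $S$ is tight. By Lemma \ref{Supermodular}, the sum of two tight subobjects is already saturated, and both their sum and their intersection are tight. Consequently these two operations commute with taking fibers. Fix a maximal chain of tight subobjects from $0$ to $F$. Let $\JJ$ consist of those of its successive quotients which are stable of slope $\mu'$. Suppose that $A'\subsetneq A''$ are tight, with no tight subobject strictly between them. By the Jordan-H\"older theorem for the lattice of tight subobjects, $A''/A'$ is isomorphic to a successive quotient of the fixed chain.

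Let $A\in S$. The tangent space $T_AS$ consists of the maps $\xi:A\to F/A$ which kill each $L_i$ and send each $A_{y_j}$ into $H_j/A_{y_j}$. Given such a $\xi$, let $K_\xi$ be its kernel, and let $C_\xi/A$ be the saturation of its image. Let $T$ be the torsion cokernel of the injection $A/K_\xi\to C_\xi/A$. Let $m_1$ be the number of marked lines not in $K_\xi$, and $m_2$ the number of marked hyperplanes not containing $C_\xi$. At each of these $m_1+m_2$ places, the injection fails to be bijective on fibers. So $m_1+m_2\leq\deg T$ by (P2). Since $A$ is tight,
\[\hat\tau(K_\xi)=-\tau(A/K_\xi)-m_1,\qquad\hat\tau(C_\xi)=\tau(C_\xi/A)-m_2.\]
Adding these, we get
\[0\geq\hat\tau(K_\xi)+\hat\tau(C_\xi)=2q'\deg T-m_1-m_2\geq\deg T.\]
Hence $T=0$, $m_1=m_2=0$, and both $K_\xi$ and $C_\xi$ are tight.

Let $K=\bigcap K_\xi$ and $C=\sum C_\xi$, where $\xi$ runs over a basis of $T_AS\neq0$. Both are tight. Moreover $K$ contains all the marked lines, and $C$ lies in all the marked hyperplanes. So $\hat\tau(A')=\tau(A'/K)$ for every saturated $A'$ between $K$ and $C$. It follows that $C/K$ is semistable of slope $\mu'$, and that its subobjects of slope $\mu'$ are exactly the nonzero $A'/K$ with $A'$ tight. In particular, $A/K$ and $C/A$ are semistable of slope $\mu'$, and their stable factors are isomorphic to members of $\JJ$.

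Now $T_AS\subseteq\Hom(A/K,C/A)$, and $C/A$ has at most $\rk F/q'$ stable factors. So one of them, say $J$, satisfies
\[n:=\hom(A/K,J)\geq q'\dim T_AS/\rk F.\]
In the category of semistable objects of slope $\mu'$, the object $J$ is simple and has only scalar endomorphisms. A basis of $\Hom(A/K,J)$ therefore defines a surjection $A/K\to J^{\oplus n}$. This proves (2).
\end{proof}

\appendix

\section{Continued Fractions}\label{Fractions}

\begin{lem}\label{Gaps}
Let $\alpha=-\infty$ or $\alpha=\mu'<\mu$. There are positive numbers $\gamma_n$, for $1\leq n<q$, such that $|z-\mu|\geq1/(n\gamma_n)$ for every rational $z>\alpha$ of denominator at most $n$, and
\[\sum_{n=1}^{q-1}\frac{\gamma_n}{n(n+1)}\leq\begin{cases}\Sigma&\text{if }\alpha=-\infty,\\ 2q'+2e&\text{if }\alpha=\mu'.\end{cases}\]
\end{lem}
\begin{proof}
Suppose $\alpha=-\infty$. Let $p_i/q_i$ be the convergents of $\mu$, so that $q_{-1}=0$, $q_0=1$, $q_k=q$ and $q_{i+1}=a_{i+1}q_i+q_{i-1}$. For $0\leq i<k$ and integers $a,m$ with $1\leq m<q_{i+1}$, the best approximation property of convergents gives
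\[|m\mu-a|\geq|q_i\mu-p_i|\geq\frac1{q_i+q_{i+1}}.\]
So we may take $\gamma_n=q_i+q_{i+1}$ for $q_i\leq n<q_{i+1}$. The sum is then
\[\sum_{i=0}^{k-1}(q_i+q_{i+1})\Big(\frac1{q_i}-\frac1{q_{i+1}}\Big)=\sum_{i=0}^{k-1}\Big(a_{i+1}+\frac{q_{i-1}}{q_i}-\frac{q_i}{q_{i+1}}\Big)\leq\Sigma.\]

Suppose $\alpha=\mu'$. If $n\leq q/(2e)$ and $z>\mu'$ has denominator at most $n$, then
\[z-\mu=(z-\mu')-(\mu-\mu')\geq\frac1{nq'}-\frac e{qq'}\geq\frac1{2nq'}.\]
So we take $\gamma_n=2q'$ in this range, which contributes at most $2q'$ to the sum. For $q/(2e)<n<q$ we use the trivial bound $|z-\mu|\geq1/(nq)$ and take $\gamma_n=q$. This range contributes at most $2e$.
\end{proof}

\end{document}
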